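\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vv}[1]{\mathbf{#1}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\we}{\wedge}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Badly approximable points on curves]{An elementary proof of the winning property of badly approximable points on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beresnevich, Nesharim and Yang proved that the weighted badly approximable points on an analytic nondegenerate curve in $\R^n$ form an absolute winning set. We give a short, self-contained proof by describing the winning strategy: Alice repeatedly deletes the median of a measure built from covolumes of rational subspaces. Fractal measures, quantitative non-divergence and Borel determinacy are not needed. Neither is analyticity, so the proof also answers their question about non-analytic curves.
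\end{abstract}

\maketitle

\section{Introduction}

Let $\rr=(r_1,\dots,r_n)$ be an $n$-tuple of \emph{weights}, that is, of non-negative real numbers with sum $1$. A point $\vv x\in\R^n$ is \emph{$\rr$-badly approximable} if
\begin{equation}\label{bad}
\inf_{q\in\N,\ \vv p\in\Z^n}\ \max_{1\le i\le n}q^{r_i}|qx_i-p_i|>0\,,
\end{equation}
and the set of such points is denoted by $\Bad(\rr)$. This paper is about the intersection of $\Bad(\rr)$ with a curve.

The subject goes back to a question of Davenport. Following the proof of Schmidt's conjecture \cite{BPV}, this question was answered for planar curves by Badziahin and Velani \cite{BV} and in higher dimensions by Beresnevich \cite{Ber} and Yang \cite{Yang}. It was conjectured in \cite{BV} that on a nondegenerate curve these points form a winning set for Schmidt's game \cite{Sch}. An, Beresnevich and Velani \cite{ABV} confirmed this in the plane. Beresnevich, Nesharim and Yang \cite{BNY} then proved it for analytic curves in every dimension, with the stronger conclusion of absolute winning.

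The proof in \cite{BNY} is indirect. A criterion from \cite{BHNS}, which rests on Borel determinacy, reduces the problem to meeting the support of every Ahlfors regular measure. A generalised Cantor set is built in this support, and its removal rates are bounded by the quantitative non-divergence theorem of Kleinbock, Lindenstrauss and Weiss \cite{KLW}. The same reduction and the same non-divergence theorem underlie the later results on vectors \cite{BNY2}, matrices \cite{Wu1}, homogeneous spaces \cite{Wu2} and analytic manifolds \cite{DS}. Our aim is to prove the theorem of \cite{BNY} directly, from calculus and linear algebra. The argument also settles the following problem, on which see also \cite{Zhao}.

\begin{prob}[{\cite[Problem 2]{BNY}}]\label{p1}
Does the absolute winning property persist on nondegenerate curves that are not analytic?
\end{prob}

As in \cite{KM}, a map $\varphi=(\varphi_1,\dots,\varphi_n)$ is \emph{nondegenerate at} $x\in\R$ if, for some $d$, it is $C^d$ near $x$ and $\varphi'(x),\dots,\varphi^{(d)}(x)$ span $\R^n$.

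\begin{thm}\label{main}
Let $\rr$ be an $n$-tuple of weights, let $U\subset\R$ be a non-empty open interval, and let $\varphi:U\to\R^n$ be nondegenerate at every point of $U$. Then $\varphi^{-1}(\Bad(\rr))$ is absolute winning on $U$.
\end{thm}

\subsection{The absolute game}

McMullen's game \cite{McM} is played as follows. Bob chooses $\beta\in(0,\frac13)$ and a compact interval $J_0$ of positive length. Given $J_i$, Alice deletes a closed interval of length at most $\beta|J_i|$, and Bob chooses a compact interval $J_{i+1}\subset J_i$ that misses it and has $|J_{i+1}|\ge\beta|J_i|$. A set $S$ is \emph{absolute winning} if Alice can force $\bigcap_iJ_i$ to meet $S$. It is \emph{absolute winning on $U$} if $S\cup(\R\setminus U)$ is absolute winning.

We only use Alice's ability to \emph{block} one point at each turn, that is, to keep it out of Bob's next interval. Blocking the midpoint at least halves the length of his interval. The same can be done for any measure.

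\begin{lemma}\label{median}
Let $B$ be Bob's current interval, $\nu$ a finite Borel measure on $\R$ and $L\in\N$. Alice can ensure that Bob's interval $B'$ after $L$ more turns satisfies $\nu(B')\le2^{-L}\nu(B)$.
\end{lemma}

\begin{proof}
At each turn she blocks a median of the restriction of $\nu$ to the current interval. Bob's reply lies strictly on one side of the median, so it carries at most half of the mass.
\end{proof}

\subsection{Corollaries to the main theorem}

The first corollary is the main theorem of \cite{BNY}.

\begin{cor}\label{analytic}
Let $\varphi:U\to\R^n$ be analytic, with $1,\varphi_1,\dots,\varphi_n$ linearly independent over $\R$. Then $\varphi^{-1}(\Bad(\rr))$ is absolute winning on $U$ for all weights $\rr$.
\end{cor}

\begin{proof}
If $\varphi$ were degenerate at $x$, all derivatives of some non-trivial linear combination of $\varphi_1,\dots,\varphi_n$ would vanish at $x$. This combination would then be constant.
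\end{proof}

Absolute winning sets have full Hausdorff dimension in every interval and are closed under countable intersections \cite{McM}. This gives the next corollary. For the curves $(x,\dots,x^n)$ it yields the solution of Bugeaud's problem found in \cite{BNY}.

\begin{cor}
For $i\in\N$, let $\rr_i$ be an $n_i$-tuple of weights and let $\vv f_i:U\to\R^{n_i}$ be nondegenerate at every point. Then $\bigcap_i\vv f_i^{-1}(\Bad(\rr_i))$ has Hausdorff dimension $1$.
\end{cor}

\subsection{Outline of the ideas and their sources}

We attach to Bob's interval at the $m$th scale a sequence of heights $h_{m,0},h_{m,1},\dots$, and Alice wins if $h_{m,0}$ stays bounded. The key fact is Proposition~\ref{step}. It says that $h_{m+1,l}$ is bounded by a constant or is much smaller than $\max\{h_{m,l},h_{m,l+1}\}$, unless Bob moves close to one of boundedly many points. Alice cannot avoid these points for all $l$ at once. She therefore weights them by $2^{-l}h_{m,l}^\gamma$ and applies Lemma~\ref{median}. This keeps $\sum_l2^{-l}h_{m,l}^\gamma$ bounded.

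Several ingredients are borrowed. From \cite{BNY} we take the matrix $H(x)$, the second diagonal action $b$, and the use of Wronskians for the initial bound. The dichotomy in Lemma~\ref{drift} is a form of the two cases in \cite[Lemma~3.5]{BNY}, which extends a lemma of \cite{Yang}. Wu \cite[\S4]{Wu1} derives a similar dichotomy from a product inequality and indexes his dangerous sets much as we index our heights; a related inequality is used in \cite[\S3]{DS}. Heights built from covolumes, with exponents concave in the dimension, are due to Eskin, Margulis and Mozes \cite{EMM}; see \cite{BQ} for a version close to ours and \cite{Kh} for their use on curves. Taking suprema of covolumes over intervals goes back to \cite{KM}. Weighting threats by a potential is the method of Erd\H os and Selfridge \cite{ES}, which appears in this subject as the potential game of \cite[Appendix~C]{FSU}.

What is new is that these ingredients combine into a one-step inequality which holds uniformly in $l$ and which Alice can use directly. This removes the fractal measures, the Cantor construction and the non-divergence theorem. Moreover, because the heights involve suprema over intervals, a Markov inequality replaces the linearisation of the curve, and large values of $l$ need no separate treatment.

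\subsection{Notation and conventions}

Coordinates in $\R^{n+1}$ are numbered from $0$ to $n$. The standard bases of $\R^{n+1}$ and of its exterior powers are $(\vv e_i)$ and $(\vv e_I)$, where $I\subset\{0,\dots,n\}$, and $\|\cdot\|$ is the Euclidean norm. Matrices act on multivectors in the usual way. For a scalar or vector function $f$ we put $\|f\|_B=\sup_{x\in B}\|f(x)\|$. Constants implied by $\ll$ and $\gg$ depend only on $\rr$, $\beta$, $\varphi$ and the data $J$, $d$ fixed in \S\ref{prelim}. In particular, they never depend on the parameters $\eps$, $L$, $T$, $m$, $l$ introduced below.

\section{Heights of intervals}

\subsection{Preliminaries}\label{prelim}

Discarding the coordinates of weight zero preserves nondegeneracy and can only make \eqref{bad} harder to satisfy. After a permutation we may therefore assume that
\[
r_1\ge\dots\ge r_n>0,\qquad\text{so that}\qquad r_n\le 1/n\le r_1\le1\,.
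\]
At each point of $U$ some derivative of $\varphi_1$ is non-zero, so the zeros of $\varphi_1'$ are isolated. Together with the endpoints of $U$ they form a countable set $Z$. Alice opens by alternately blocking midpoints and successive points of $Z$. If she went on forever, Bob's intervals would shrink to a point outside $Z$. So after finitely many turns either Bob's interval misses $U$, and she has won, or it is an interval $J\subset U$ with the following property for some $d\in\N$:
\begin{equation}\label{J}
\begin{gathered}
\text{$\varphi$ is $C^d$ near $J$, and at every $x\in J$}\\
\text{we have $\varphi_1'(x)\ne0$ and $\varphi'(x),\dots,\varphi^{(d)}(x)$ span $\R^n$.}
\end{gathered}
\end{equation}
Fix $J$ and $d$, and put $N=2d$. Write
\[
\tilde\varphi=(1,\varphi_1,\dots,\varphi_n),\qquad F_{\vv c}=\vv c\cdot\tilde\varphi\quad(\vv c\in\R^{n+1}),\qquad W(F,G)=FG'-F'G\,.
\]
Let $H(x)$ be the matrix with rows $\tilde\varphi(x),\tilde\varphi'(x),\vv e_2,\dots,\vv e_n$. Its determinant is $\varphi_1'(x)$.

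\subsection{Rational subspaces}

For a rational subspace $V\subset\R^{n+1}$, let $\vv v_V$ be the wedge product of a basis of $V\cap\Z^{n+1}$. It is defined up to sign, and $\vv v_{\{0\}}=1$. We split any multivector as
\[
\vv w=\vv w_{01}+\vv w_0+\vv w_1+\vv w_\varnothing\,,
\]
where the four terms collect the $\vv e_I$ for which $I\cap\{0,1\}$ is $\{0,1\}$, $\{0\}$, $\{1\}$ and $\varnothing$ respectively. Part (i) of the next lemma is \cite[Lemma~5.6]{EMM}.

\begin{lemma}\label{wedge}
{\rm(i)} For any matrix $X$ and rational subspaces $V,V'$,
\[
\|X\vv v_{V\cap V'}\|\,\|X\vv v_{V+V'}\|\le\|X\vv v_V\|\,\|X\vv v_{V'}\|\,.
\]
{\rm(ii)} If $\vv w$ is decomposable, then $\|\vv w_{01}\|\,\|\vv w_\varnothing\|\le\|\vv w_0\|\,\|\vv w_1\|$.
\end{lemma}

\begin{proof}
Any decomposable multivectors $\vv u,\vv s,\vv t$ satisfy
\begin{equation}\label{had}
\|\vv u\|\,\|\vv u\we\vv s\we\vv t\|\le\|\vv u\we\vv s\|\,\|\vv u\we\vv t\|\,.
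\end{equation}
Indeed, we may take the factors of $\vv s$ and $\vv t$ orthogonal to those of $\vv u$, and then \eqref{had} is Hadamard's inequality $\|\vv s\we\vv t\|\le\|\vv s\|\,\|\vv t\|$.

For (i), put $\vv u=\vv v_{V\cap V'}$ and extend bases to write $\vv v_V=\vv u\we\vv s$ and $\vv v_{V'}=\vv u\we\vv t$. Then $\vv u\we\vv s\we\vv t$ is a non-zero integer multiple of $\vv v_{V+V'}$. Now apply \eqref{had} to $X\vv u$, $X\vv s$, $X\vv t$.

For (ii) we may assume that $\vv w_{01}\ne\vv0$. By Gaussian elimination, $\vv w=(\vv e_0+\vv s)\we(\vv e_1+\vv t)\we\vv u$, where $\vv s$, $\vv t$ and the factors of $\vv u$ lie in the span of $\vv e_2,\dots,\vv e_n$. Expanding this product turns (ii) into \eqref{had}.
\end{proof}

\begin{lemma}\label{coord}
Let $V$ be a rational subspace of dimension $k$ and let $f_I(x)$ be the $\vv e_I$-coordinate of $H(x)\vv v_V$. For sets $K\subset\{2,\dots,n\}$ of the appropriate size\/{\rm:}
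\begin{enumerate}
\item[{\rm(i)}] $f_K$ is constant\/{\rm;}
\item[{\rm(ii)}] $f_{\{0\}\cup K}=F_{\vv c}$ and $f_{\{1\}\cup K}=F_{\vv c}'$ for some $\vv c\in\Z^{n+1};$
\item[{\rm(iii)}] $f_{\{0,1\}\cup K}=W(F_{\vv c},F_{\vv c'})$ for some $\vv c,\vv c'\in\Z^{n+1}$. If $k\ge2$, then for at least one $K$ this holds with $\vv c\we\vv c'\neq\vv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vv c_1,\dots,\vv c_k$ be a basis of $V\cap\Z^{n+1}$. Then $f_I$ is a $k\times k$ determinant. It has the row $(F_{\vv c_i})_i$ if $0\in I$, the row $(F'_{\vv c_i})_i$ if $1\in I$, and a constant integer row $(\vv c_i\cdot\vv e_j)_i$ for each $j\in K$. This gives (i), and expansion along the first row gives (ii).

In (iii) there are $k-2$ constant rows, so we can choose the basis to make them vanish in the first two columns. Then $f_I=sW(F_{\vv c_1},F_{\vv c_2})$ with $s\in\Z$, and $s\neq0$ if the constant rows are linearly independent. They are independent for some $K$, because the rows $(\vv c_i\cdot\vv e_j)_i$ with $j\ge2$ have rank at least $k-2$.
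\end{proof}

\subsection{Estimates on short intervals}

On short intervals all these functions behave like polynomials of degree at most $N$. The precise statement follows. Its proof is an application of Taylor's formula and is given in \S\ref{sec-short}.

\begin{prop}\label{short}
Let $0<\eps\le1$. Every compact interval $B\subset J$ of sufficiently small positive length has the following properties.
\begin{enumerate}
\item[{\rm(a)}] For every diagonal matrix $g$ and rational subspace $V$ there are at most $N$ closed intervals of length $\eps|B|$ such that, for all $x\in B$ outside them,
\[
\|gH(x)\vv v_V\|\gg\eps^N\|gH\vv v_V\|_B\,.
\]
\item[{\rm(b)}] $\|F'_{\vv c}\|_B\ll|B|^{-1}\|F_{\vv c}\|_B$ for all $\vv c$.
\item[{\rm(c)}] There is $\delta=\delta(B)>0$ such that $\|F_{\vv c}\|_B\ge\delta\|\vv c\|$ and $\|W(F_{\vv c},F_{\vv c'})\|_B\ge\delta\|\vv c\we\vv c'\|$ for all $\vv c,\vv c'$.
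\end{enumerate}
\end{prop}

\subsection{The construction of the heights}\label{heights}

Let $L$ be an integer, sufficiently large in terms of $\rr,\beta,\varphi,J,d$, and put
\[
T=\beta^{-2NL/r_n},\qquad A=3N+2,\qquad \mu=\frac{1+r_1}{n+1}\,.
\]
Note that $r_n\le\mu\le1$ and $n\mu\le2$. Define the unimodular matrices
\[
a=\diag(T,T^{-r_1},\dots,T^{-r_n}),\qquad b=\diag(T^{-\mu},T^{n\mu},T^{-\mu},\dots,T^{-\mu}),
\]
and let $g_{m,l}=a^{m+l}b^l$ for integers $m,l\ge0$. Then
\begin{equation}\label{neigh}
a^{-1}g_{m+1,l}=g_{m,l}\qquad\text{and}\qquad b\,g_{m+1,l}=g_{m,l+1}\,.
\end{equation}
The choice of $\mu$ makes the ratio of the first two diagonal entries of $g_{m,l}$ equal to $T^{(1+r_1)m}$ for every $l$.

Put $\rho_m=T^{5-(1+r_1)m}$. Choose $m_0\in\N$ so large that $\rho_{m_0}<|J|$ and that Proposition~\ref{short} applies to all intervals of length at most $\rho_{m_0}$ for the three values $\eps=T^{-3}$, $\eps=(2N+1)^{-1}$ and $\eps=\beta^L$. For $m\ge m_0$, let $B_m$ be the first of Bob's intervals of length at most $\rho_m$; Alice's strategy will ensure that it exists. By the rules of the game,
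\begin{equation}\label{length}
B_{m+1}\subset B_m\subset J\qquad\text{and}\qquad\beta\rho_m<|B_m|\le\rho_m\,.
\end{equation}
For $m\ge m_0$, $l\ge0$ and a rational subspace $V$ of dimension $k$, define
\[
\Delta_{m,l}(V)=\|g_{m,l}H\vv v_V\|_{B_m},\qquad h_{m,l}(V)=\frac{T^{-(A+2)k(n+1-k)}}{\Delta_{m,l}(V)}\,.
\]
The \emph{heights} of $B_m$ are the numbers
\[
h_{m,l}=\sup_V h_{m,l}(V)\qquad(l\ge0),
\]
where $V$ runs over all rational subspaces, including $\{0\}$ and $\R^{n+1}$. Thus $h_{m,l}\ge1$.

\section{Estimates for the heights}

The results of this section hold however the players move.

\begin{lemma}\label{basic}
For $m\ge m_0$, $l\ge0$ and rational subspaces $V,V'${\rm:}
\begin{enumerate}
\item[{\rm(i)}] $h_{m+1,l}(V)\le T^Ah_{m,l}(V);$
\item[{\rm(ii)}] $\Delta_{m,l}(V\cap V')\,\Delta_{m,l}(V+V')\ll\Delta_{m,l}(V)\,\Delta_{m,l}(V');$
\item[{\rm(iii)}] for each $m$, the sequence $(h_{m,l})_{l\ge0}$ is bounded.
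\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{length}, $|B_{m+1}|>\beta T^{-2}|B_m|>NT^{-3}|B_m|$. So $B_{m+1}$ is not covered by the intervals that Proposition~\ref{short}(a) provides for $B_m$ and $\eps=T^{-3}$. Since $a^{-1}$ has norm at most $T$ on multivectors,
\[
\Delta_{m+1,l}(V)\ge T^{-1}\|g_{m,l}H\vv v_V\|_{B_{m+1}}\gg T^{-1-3N}\Delta_{m,l}(V)\,.
\]
As $T$ is large, the spare power of $T$ in $T^A$ absorbs the implied constant.

(ii) Apply Proposition~\ref{short}(a) with $\eps=(2N+1)^{-1}$ to $V\cap V'$ and to $V+V'$. Choose $x\in B_m$ outside the resulting $2N$ or fewer intervals, and use Lemma~\ref{wedge}(i) with $X=g_{m,l}H(x)$.

(iii) By (i) it suffices to consider $m=m_0$. The top entry of $g_{m_0,l}$ is at least $1$, because $\mu\le1$. The entries with index $j\ge2$ are at most $1$ and the determinant is $1$, so $g_{m_0,l}$ also multiplies each $\vv e_{\{0,1\}\cup K}$ by a factor at least $1$. Now consider the $\vv e_0$-coordinate if $\dim V=1$, and the coordinate given by Lemma~\ref{coord}(iii) if $\dim V\ge2$. Non-zero integer multivectors have norm at least $1$, so Proposition~\ref{short}(c) gives $\Delta_{m_0,l}(V)\ge\delta(B_{m_0})$ for all $l$ and all $V\ne\{0\}$.
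\end{proof}

The next lemma is the source of the contraction. All three suprema in it are taken over the same interval $B_m$.

\begin{lemma}\label{drift}
If $1\le\dim V\le n$, then
\[
\min\{\Delta_{m,l}(V),\Delta_{m,l+1}(V)\}\ll T^{-r_n}\|g_{m+1,l}H\vv v_V\|_{B_m}\,.
\]
\end{lemma}

\begin{proof}
Put $\vv w(x)=g_{m+1,l}H(x)\vv v_V$ and $M=\|\vv w\|_{B_m}$. By Lemma~\ref{coord}(ii), the coordinates of $\vv w_1$ are the derivatives of those of $\vv w_0$, multiplied by $T^{-(1+r_1)(m+1)}$. Hence Proposition~\ref{short}(b) and \eqref{length} give
\begin{equation}\label{w1}
\|\vv w_1\|_{B_m}\ll T^{-(1+r_1)(m+1)}|B_m|^{-1}M\ll T^{-6}M\,.
\end{equation}
By Lemma~\ref{wedge}(ii), $\|\vv w_{01}(x)\|\,\|\vv w_\varnothing\|\ll T^{-6}M^2$ for all $x\in B_m$. Since $\vv w_\varnothing$ does not depend on $x$,
\begin{equation}\label{dich}
\text{either}\qquad\|\vv w_\varnothing\|\le T^{-3}M\qquad\text{or}\qquad\|\vv w_{01}\|_{B_m}\ll T^{-3}M\,.
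\end{equation}
The matrices $a^{-1}$ and $b$ multiply the norms of the four components by at most the following factors:
\[
\begin{array}{c|cccc}
 &\vv w_{01}&\vv w_0&\vv w_1&\vv w_\varnothing\\ \hline
a^{-1}&T^{-r_n}&T^{-r_n}&T&T\rule{0pt}{2.6ex}\\
b&T^2&T^{-r_n}&T^2&T^{-r_n}
\end{array}
\]
Indeed, if $0\in I$ then $a^{-1}\vv e_I=T^{-\sum_{j\notin I}r_j}\vv e_I$, and the sum is non-empty because $\dim V\le n$. If $1\notin I$ then $b\,\vv e_I=T^{-\mu\dim V}\vv e_I$, and $\mu\dim V\ge r_n$. The other four entries bound the operator norms.

Combining the table with \eqref{w1}, we get $\|a^{-1}\vv w\|_{B_m}\ll T^{-r_n}M$ in the first case of \eqref{dich}, and $\|b\,\vv w\|_{B_m}\ll T^{-r_n}M$ in the second. By \eqref{neigh}, the left hand sides are $\Delta_{m,l}(V)$ and $\Delta_{m,l+1}(V)$.
\end{proof}

Let $C=\max\{1,\|1/\varphi_1'\|_J\}$.

\begin{prop}\label{step}
For $m\ge m_0$ and $l\ge0$ there is a family $\cE_{m,l}$ of at most $nN$ closed intervals of length $\beta^L|B_m|$, depending only on $m$, $l$ and $B_m$, with the following property. If $B_{m+1}$ meets none of them, then
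\begin{equation}\label{contr}
h_{m+1,l}\le\max\bigl\{C,\ T^{-r_n/3}h_{m,l},\ T^{-r_n/3}h_{m,l+1}\bigr\}\,.
\end{equation}
\end{prop}

\begin{proof}
Call $V$ \emph{critical} if $h_{m,l}(V)>T^{-A-1}h_{m,l}$. We claim that there is at most one critical subspace of each dimension. Suppose that $V\neq V'$ are critical of dimension $k$. Then $V\cap V'$ and $V+V'$ have dimensions $k-j$ and $k+j$ for some $j\ge1$. The function $\sigma(k)=k(n+1-k)$ satisfies $\sigma(k-j)+\sigma(k+j)=2\sigma(k)-2j^2$, so Lemma~\ref{basic}(ii) gives
\begin{align*}
T^{-2A-2}h_{m,l}^2&<h_{m,l}(V)\,h_{m,l}(V')\\
&\ll T^{-2(A+2)j^2}h_{m,l}(V\cap V')\,h_{m,l}(V+V')\le T^{-2A-4}h_{m,l}^2\,.
\end{align*}
Since $h_{m,l}$ is finite and $T$ is large, this is impossible.

Let $\cE_{m,l}$ consist of the intervals given by Proposition~\ref{short}(a), with $B=B_m$, $\eps=\beta^L$ and $g=g_{m+1,l}$, for the critical subspaces of dimensions $1,\dots,n$. Suppose that $B_{m+1}$ misses them. We bound $h_{m+1,l}(V)$ for each $V$.

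If $V$ is $\{0\}$ or $\R^{n+1}$, then $h_{m+1,l}(V)\le C$, because $\det H=\varphi_1'$. If $V$ is not critical, then $h_{m+1,l}(V)\le T^{-1}h_{m,l}$ by Lemma~\ref{basic}(i). For the remaining $V$, the choice of $\cE_{m,l}$, Lemma~\ref{drift} and the identity $\beta^{NL}=T^{-r_n/2}$ give
\[
\Delta_{m+1,l}(V)\gg\beta^{NL}\|g_{m+1,l}H\vv v_V\|_{B_m}\gg T^{r_n/2}\min\{\Delta_{m,l}(V),\Delta_{m,l+1}(V)\}\,.
\]
As $T$ is large, $h_{m+1,l}(V)\le T^{-r_n/3}\max\{h_{m,l},h_{m,l+1}\}$.
\end{proof}

\section{Proof of the main theorem}

Define $\gamma>0$ by $T^{A\gamma}=2^{L/2}$. Since $\log T$ is proportional to $L$, the number $\gamma$ does not depend on $L$. Put
\[
\Phi_m=\sum_{l\ge0}2^{-l}h_{m,l}^\gamma\,,
\]
which is finite by Lemma~\ref{basic}(iii).

\subsection{The strategy}

Alice blocks midpoints until $B_{m_0}$ appears. When $B_m$ appears, she forms a measure $\nu_m$ by placing, for each $l\ge0$, the mass $2^{-l}h_{m,l}^\gamma$ at both endpoints of every interval in $\cE_{m,l}$. The total mass is at most $2nN\Phi_m$. By Lemma~\ref{median}, in $L$ turns she forces Bob into an interval $B'$ with
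\[
\nu_m(B')\le2^{-L}\cdot2nN\Phi_m\,.
\]
We have $|B'|\ge\beta^L|B_m|>\beta^{L+1}\rho_m>\rho_{m+1}$, so $B_{m+1}$ is still to come. She blocks midpoints until it appears.

Call $l$ \emph{exposed} if $B_{m+1}$ meets an interval of $\cE_{m,l}$. In that case $B'$ also meets this interval and is at least as long, so $B'$ contains one of its endpoints. Therefore
\[
\sum_{l\text{ exposed}}2^{-l}h_{m,l}^\gamma\le\nu_m(B')\le2^{-L}\cdot2nN\Phi_m\,.
\]
For exposed $l$ we use Lemma~\ref{basic}(i), which gives $h_{m+1,l}^\gamma\le2^{L/2}h_{m,l}^\gamma$. For all other $l$ we use \eqref{contr}. Since $\sum_l2^{-l}h_{m,l+1}^\gamma\le2\Phi_m$, we obtain
\[
\Phi_{m+1}\le\bigl(2nN\,2^{-L/2}+3T^{-\gamma r_n/3}\bigr)\Phi_m+2C^\gamma\le\tfrac12\Phi_m+2C^\gamma\,,
\]
provided that $L$ is large. Hence $\Phi_m$ is bounded, and so is $h_{m,0}$. In particular,
\begin{equation}\label{lower}
\inf\bigl\{\Delta_{m,0}(V):m\ge m_0,\ \dim V=n\bigr\}>0\,.
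\end{equation}

\subsection{The outcome is badly approximable}

Let $x$ be the common point of the intervals $B_m$. Deducing $\varphi(x)\in\Bad(\rr)$ from \eqref{lower} is an instance of Dani's correspondence, and we give the computation.

Take $q\in\N$ and $\vv p\in\Z^n$, and put $\vv z=(q,\vv p)$ and $V=\vv z^\perp$. The Hodge dual $*\vv z$ is a non-zero integer multiple of $\vv v_V$. By Cramer's rule, every invertible matrix $X$ satisfies
\[
\|X\vv v_V\|\le\|X(*\vv z)\|=|\det X|\,\|(X^{\mathsf T})^{-1}\vv z\|\,.
\]
For $X=a^mH(y)$ we have $(X^{\mathsf T})^{-1}\vv z=a^{-m}(\xi_0,\dots,\xi_n)$, where the $\xi_i$ are the coefficients expressing $\vv z$ in terms of the rows of $H(y)$:
\[
\xi_0=q,\qquad\xi_1=\frac{p_1-q\varphi_1(y)}{\varphi_1'(y)},\qquad\xi_j=p_j-q\varphi_j(y)-\xi_1\varphi_j'(y)\quad(j\ge2).
\]
Since $r_1$ is the largest weight, it follows that
\[
\Delta_{m,0}(V)\ll T^{-m}q+\sup_{y\in B_m}\max_iT^{r_im}|q\varphi_i(y)-p_i|\,.
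\]
Replacing $y$ by $x$ changes the last term by $\ll T^{r_1m}q\rho_m=T^5\cdot T^{-m}q$. So, by \eqref{lower}, there is $c>0$ such that
\[
\max\Bigl\{T^{-m}q,\ \max_iT^{r_im}|q\varphi_i(x)-p_i|\Bigr\}\ge c
\]
for all $q$, $\vv p$ and $m\ge m_0$. Given $q$, take the least $m\ge m_0$ with $T^{-m}q<c$. Then $T^m\le c'q$, where $c'=\max\{T^{m_0},T/c\}\ge1$, and therefore $\max_iq^{r_i}|q\varphi_i(x)-p_i|\ge c/c'$. Thus $\varphi(x)\in\Bad(\rr)$, and Theorem~\ref{main} is proved. \qed

\section{Proof of the estimates on short intervals}\label{sec-short}

\begin{proof}[Proof of Proposition~\ref{short}]
Write $B=[x_0,x_0+\rho]$ with $\rho\le1$. Below, $o(\cdot)$ refers to $\rho\to0$ and is uniform in $x_0$ and in the coefficient vectors. For $F=F_{\vv c}$, put $\hat F(y)=F(x_0+\rho y)$ for $0\le y\le1$. Let $P_F$ be the Taylor polynomial of $\hat F$ of degree $d$ at $0$, and let $\|P_F\|$ be the Euclidean norm of its coefficients.

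By \eqref{J}, the vectors $\tilde\varphi(x_0),\dots,\tilde\varphi^{(d)}(x_0)$ span $\R^{n+1}$ for every $x_0\in J$. By compactness, $\|P_F\|\gg\rho^d\|\vv c\|$. In particular, the linear map $\vv c\mapsto P_F$ is injective. The $d$th derivative of $\hat F-P_F$ is $o(\rho^d\|\vv c\|)$, by the uniform continuity of $\varphi^{(d)}$ on $J$, and the lower derivatives vanish at $0$. Hence
\begin{equation}\label{taylor}
\|\hat F-P_F\|_{C^1[0,1]}=o(\|P_F\|)\,.
\end{equation}
All norms on polynomials of degree at most $d$ are equivalent. So for small $\rho$ we get $\rho\|F'\|_B\ll\|P_F\|\ll\|F\|_B$, which proves (b) and the first half of (c).

Now let $F=F_{\vv c}$ and $G=F_{\vv c'}$ with $\vv c\we\vv c'\ne\vv0$. Changing the basis of the plane spanned by $\vv c,\vv c'$ multiplies $W(F,G)$ by a non-zero constant, so we may assume that $P_F$ and $P_G$ are orthonormal. Then \eqref{taylor} gives
\begin{equation}\label{wronsk}
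\rho\,W(F,G)(x_0+\rho y)=W(P_F,P_G)(y)+o(1)\qquad(0\le y\le1).
\end{equation}
Two linearly independent polynomials have a non-zero Wronskian, so $\|W(P_F,P_G)\|_{[0,1]}\gg1$ by the compactness of the set of orthonormal pairs. Thus, for small $\rho$, no such $W(F,G)$ vanishes identically on $B$. The second half of (c) follows by taking the minimum of $\|W(F_{\vv c},F_{\vv c'})\|_B$ over orthonormal pairs $\vv c,\vv c'$.

It remains to prove (a). Let $f$ be a coordinate of $gH\vv v_V$ for which $\|f\|_B$ is largest; we may assume that it is not zero. By Lemma~\ref{coord} and the identity $F'=W(1,F)$, the function $f$ has the form $F_{\vv c}$ or $W(F_{\vv c},F_{\vv c'})$ with real $\vv c,\vv c'$. So, by \eqref{taylor} and \eqref{wronsk}, if $\rho$ is small in terms of $\eps$, there is a non-zero polynomial $P$ of degree at most $N$ with
\[
\|f-P\|_B\le\tfrac12(\eps/3)^N\|P\|_B\,.
\]
Take the closed intervals of length $\eps|B|$ centred at the real parts of the complex roots of $P$. If $x\in B$ lies outside them, then for every root $z$ and every $y\in B$,
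\[
|y-z|\le|x-z|+|B|\le(3/\eps)|x-z|\,.
\]
Multiplying over the roots gives $|P(x)|\ge(\eps/3)^N\|P\|_B$. Therefore
\[
\|gH(x)\vv v_V\|\ge|f(x)|\ge\tfrac12(\eps/3)^N\|P\|_B\gg\eps^N\|f\|_B\gg\eps^N\|gH\vv v_V\|_B\,.\qedhere
\]
\end{proof}

\section{Final remarks}

The proof also allows countably many points of $U$ at which $\varphi$ is degenerate, since Alice can add them to the set $Z$ of \S\ref{prelim}. Nondegeneracy almost everywhere is not enough. For example, let $f$ be a smooth function that vanishes on the middle third Cantor set and is analytic and non-affine on each of its gaps. If $r_2>0$, then Dirichlet's theorem shows that $(x,f(x))\notin\Bad(r_1,r_2)$ for every $x$ in the Cantor set. However, every absolute winning set meets that set \cite{BFKRW}.

Datta and Shao \cite{DS} have extended Corollary~\ref{analytic} to analytic manifolds. Our Lemma~\ref{median} and Proposition~\ref{short}(a) are one-dimensional, and we have not treated the following question.

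\begin{prob}
Can heights of this kind be used to prove the hyperplane absolute winning property on finitely smooth nondegenerate manifolds of any dimension?
\end{prob}

\end{document}
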